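\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\E}{\mathbf E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title[$\Phi^4_3$ on the percolation cluster]{Deterministic renormalization of the $\Phi^4_3$ model on the percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the lattice $\phi^4$ model on the three-dimensional supercritical percolation cluster converges to the $\Phi^4_3$ measure, for almost every environment and at a polynomial rate, with a mass counterterm that is deterministic and equal at all sites.
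\end{abstract}

\maketitle

\section{Introduction}

Take the giant cluster of supercritical bond percolation on a three-dimensional discrete torus of side $n$. Put at each site a real spin with a quartic potential, and couple the spins through the open bonds. When no bond is missing and the mass is tuned as a function of $n$, the rescaled spin field converges to the $\Phi^4_3$ measure of constructive field theory \cite{GJ}, \cite{BFS}, \cite{HM}, \cite{HSt}. When bonds are missing but there is no quartic term, the limit is a Gaussian free field with a homogenized covariance \cite{ASS}. We ask what happens when disorder and interaction are both present.

This is a problem of stochastic homogenization for a singular field theory. The periodic version has been studied for the associated Langevin equations, by Chen and Xu \cite{CX1}, \cite{CX2} and by Hairer and Singh \cite{HS}. There the coefficients are uniformly elliptic and H\"older continuous, and the counterterms are functions that oscillate with the coefficients. Clozeau and Singh \cite{CS} renormalize two-dimensional equations with random coefficients by means of random counterterms, and present this as a preliminary step towards stochastic homogenization. Chen and Yang \cite{CY} treat rough spaces in the range where Wick ordering suffices. We know of no published scaling limit for $\Phi^4_3$ in a random medium.

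In a dilute magnet only one parameter, the temperature, can be tuned. A counterterm that depends on the site and on the sample changes the model. We prove that a single deterministic number is enough, at every coupling and in the whole supercritical phase. The difficulty is that the counterterm called for at a site $x$ is proportional to $n$ times the effective resistance from $x$ to infinity. After subtracting any constant, a random mass of order $n$ remains, as large as the divergence that had to be cancelled.

Our main step is a {\em replacement} of this random mass by a constant. We divide the field by the exponential of a corrector, in the manner of the ground state transformation and of its use for singular potentials in \cite{HL}. This removes the large mass but changes the Green function, and therefore changes the counterterm again. We compute this feedback and show that it averages to a finite constant. The input is the local limit theorem of Dario and Gu \cite{DG}. The corrected field is then compared with the continuum through a {\em cutoff theorem}, which needs only an on-diagonal heat kernel bound and depends polynomially on the constant in that bound. To prove it we differentiate in the cutoff, following Polchinski \cite{Po}, and estimate the derivative with a crude form of the variational method of Barashkov and Gubinelli \cite{BG}.

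The proof also covers i.i.d.\ conductances on the open bonds and an additional i.i.d.\ mass of order $n$, so we include both. The result concerns the Gibbs measure in a fixed macroscopic volume. We make no claim about the dynamics or about the critical point in infinite volume.

Section \ref{s2} contains the definitions and the main theorem. In Section \ref{s3} we define the corrected field and deduce the theorem from the replacement and from the cutoff theorem. These are proved in Sections \ref{s4} and \ref{s5}, which are independent of each other.

\section{Definitions and main results}
\label{s2}

\subsection{The random environment}

Fix $\underline\omega\in(0,1]$. Attach to the bonds of $\bb Z^3$ i.i.d.\ conductances $\omega_e\in\{0\}\cup[\underline\omega,1]$, and call $e$ open if $\omega_e>0$. We assume that $\bb P(\omega_e>0)$ exceeds the critical probability of bond percolation. Let $\zeta_x$, $x\in\bb Z^3$, be i.i.d., bounded, centered and independent of $\omega$. Bernoulli percolation is the case $\underline\omega=1$, $\zeta=0$.

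Let $\mc C$ be the infinite cluster, $\theta=\bb P(0\in\mc C)$ and $\bb E_0=\bb E[\,\cdot\,|\,0\in\mc C]$. The walk on $\mc C$ with jump rates $\omega_e$ rescales to a Brownian motion with generator $D\Delta$, for a deterministic $D>0$ (see \cite{DG}). Put
\[
\mc Lf(x)=\frac1D\sum_{y}\omega_{xy}\big(f(y)-f(x)\big),\qquad Q_s=e^{s\mc L},
\]
and let $q_s(x,y)$ be $\theta$ times the transition probability of $Q_s$. For a bond $e=\{y,z\}$ put $\mc E_e(f)=\omega_e(f(y)-f(z))^2/(\theta D)$. Finally, let
\[
a=\bb E_0\int_0^\infty q_s(0,0)\,ds .
\]
This is $\theta D$ times the mean effective resistance from the origin to infinity. It is finite by Proposition \ref{pDG} below.

\subsection{The $\phi^4$ model on the cluster}

We define an environment on the torus $(\bb Z/n\bb Z)^3$ by using the variables $\zeta_x$ and $\omega_{x,x+e_i}$ with $x\in\{0,\dots,n-1\}^3$. Let $\mc C_n$ be a largest open cluster of the torus. Let $m_n$ give mass $1/(\theta n^3)$ to each site of $\mc C_n$, and let $L_n=n^2\mc L$. Then $\int f(-L_nf)\,dm_n=n^{-1}\sum_e\mc E_e(f)$.

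Given $\lambda>0$ and a number $r_n$, the $\phi^4$ model is the probability measure
\begin{equation}
\label{model}
\pi_n(d\phi)\propto\exp\Big\{-\frac1{2n}\sum_e\mc E_e(\phi)-\int\Big(\frac\lambda4\phi^4+\frac{r_n+n\zeta}2\phi^2\Big)dm_n\Big\}\prod_{x\in\mc C_n}d\phi(x).
\end{equation}
Functions on $\bb T^3=(\bb R/\bb Z)^3$ are evaluated at sites by identifying $x$ with $x/n$. The rescaled field is the random distribution $\Phi_n(f)=\int f\phi\,dm_n$.

\subsection{The continuum limit}

Let $\bar p_s$ be the kernel of $e^{-s(1-\Delta)}$ on $\bb T^3$ and let $\bar G_t=\int_t^\infty\bar p_s\,ds$. For $t>0$, let $\bar\mu_t$ be the law of the smooth centered Gaussian field with covariance $\bar G_t$. Given $r\in\bb R$, define $\bar\nu_t\propto e^{-\bar V_t}\bar\mu_t$, where
\[
\bar V_t(\phi)=\int_{\bb T^3}\Big(\frac\lambda4\wick{\phi^4}+\frac12\Big(r+6\lambda^2\int\bar G_t(0,z)^3dz\Big)\wick{\phi^2}\Big)dx
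\]
and the Wick powers refer to $\bar\mu_t$. The $\Phi^4_3$ measure $\bar\nu$ with parameters $\lambda,r$ is the limit of $\bar\nu_t$ as $t\to0$. The existence of this limit is part of the proof below.

\begin{theorem}
\label{t1}
Fix $\lambda>0$. There are constants $\kappa\in\bb R$ and $c>0$, depending only on $\lambda$ and on the law of the environment, with the following property. Let $r\in\bb R$ and
\begin{equation}
\label{rn}
r_n=-3a\lambda\,n+\frac{3\lambda^2}{8\pi^2}\log n+\kappa+r .
\end{equation}
For almost every environment, for all large $n$ and all real $f\in C^\infty(\bb T^3)$,
\[
\Big|\int e^{i\Phi_n(f)}d\pi_n-\int e^{i\phi(f)}d\bar\nu\Big|\le n^{-c}\big(1+\|f\|_{H^3}\big)^2 .
\]
In particular, the law of $\Phi_n$ converges to $\bar\nu$ in $\mc D'(\bb T^3)$.
\end{theorem}

The limit does not depend on the law of the environment. The case $\omega\equiv1$, $\zeta=0$ identifies it with the limit of the usual lattice approximation. A formula for $\kappa$ is given in \eqref{kappa}.

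\section{The corrected field}
\label{s3}

\subsection{Locally renormalized models}

A {\em network} consists of a finite set $\Lambda$, a measure $m$ of full support with $m(\Lambda)\le2$, a Markov generator $L$ that is self-adjoint in $L^2(m)$, and two functions $g>0$ and $w$ on $\Lambda$. Kernels, norms and the product $\la\cdot,\cdot\ra$ refer to $m$. Put
\[
A=1-L,\qquad P_s=e^{-sA},\qquad G_t=\int_t^\infty P_s\,ds,
\]
and let $p_s(x,y)$ be the kernel of $P_s$. For $t\ge0$ let $\mu_t$ be the centered Gaussian measure with covariance $G_t(x,y)$. Define $\nu_t\propto e^{-V_t}\mu_t$ by
\[
V_t(\phi)=\int\Big(\frac g4\wick{\phi^4}+\frac{w+b_t}2\wick{\phi^2}\Big)dm,\qquad
b_t(x)=6g(x)\int G_t(x,y)^3g(y)\,m(dy),
\]
with Wick powers relative to $\mu_t$. For $M\ge2$ we call the network {\em $M$-regular} if
\[
p_s(x,y)\le Ms^{-3/2}\ \text{ for all } s>0,\ x,y,\qquad M^{-1}\le g\le M,\qquad |w|\le M .
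\]

\begin{theorem}[Cutoff theorem]
\label{t2}
There is a universal constant $C$ such that, for every $M$-regular network, every $f:\Lambda\to\bb R$ and every $t\in(0,1]$,
\[
\big|\nu_t(e^{i\la f,\phi\ra})-\nu_0(e^{i\la f,\phi\ra})\big|\le CM^C(1+\|f\|_2)^2\,t^{1/5}.
\]
\end{theorem}

\subsection{The corrected field}

The measure $\pi_n$ is of the form $\nu_0$ for a network with generator $L_n$. However, its function $w$ is in general of order $n$, and then Theorem \ref{t2} gives nothing. We therefore pass to the {\em corrected field} $\psi=\phi/u$, with a positive function $u$ to be chosen. Define a network on $\mc C_n$ by
\[
\tilde m=u^2m_n,\qquad \tilde Lf(x)=\frac{n^2}D\sum_y\omega_{xy}\frac{u(y)}{u(x)}\big(f(y)-f(x)\big),\qquad g=\lambda u^2,
\]
and, marking its operators and its counterterm with a tilde,
\begin{equation}
\label{w}
w(x)=r_n+n\zeta_x-1-\frac{L_nu(x)}{u(x)}+3\lambda u(x)^2\tilde G_0(x,x)-\tilde b_0(x).
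\end{equation}
Summation by parts gives
\[
\int u\psi\,(-L_n)(u\psi)\,dm_n=\int\psi(-\tilde L\psi)\,d\tilde m-\int\frac{L_nu}u\,\psi^2\,d\tilde m .
\]
Hence the law of $\psi$ under $\pi_n$ is exactly the measure $\nu_0$ of this network.

\begin{proposition}[Replacement of the mass]
\label{p1}
There is a constant $\kappa$, independent of $r$, such that the following holds when $r_n$ is given by \eqref{rn}. For every $\epsilon>0$, almost surely and for all large $n$, there is a function $u$ with $\|u-1\|_\infty\le n^{-1/11}$ for which:
\begin{itemize}
\item[i)] the corrected network is $n^\epsilon$-regular;
\item[ii)] for every $F\in H^3(\bb T^3)$,
\[
\Big|\int F\,d\tilde m-\int_{\bb T^3}F\,dx\Big|+\Big|\int F\,(w-r)\,d\tilde m\Big|\le n^{-1/11}\|F\|_{H^3};
\]
\item[iii)] for $t\in[n^{-1/11},1]$, the operator on $L^2(\tilde m)$ with kernel $\tilde G_t-\bar G_t$ has norm at most $n^{-1/11}/t$.
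\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{t1}}

We use Gaussian hypercontractivity freely: for polynomials of bounded degree in Gaussian variables all moments are equivalent, and the tails are stretched exponential \cite[Chapters 5 and 6]{Jan}.

Let $0<\epsilon<\gamma<1/11$ and $t\in[n^{-\gamma},2n^{-\gamma}]$. Work with the corrected network, which is $(1/t)$-regular for large $n$. Call a quantity {\em small} if it is at most $Cn^{-c}t^{-C}$, with exponents $c,C>0$ independent of $\gamma$ and $\epsilon$.

We first couple the two Gaussian fields. Let $G$ and $G'$ be the nonnegative operators on $L^2(\tilde m)$ with kernels $\tilde G_t$ and $\bar G_t$. For a standard Gaussian vector $\xi$ of $L^2(\tilde m)$, put $X=G^{1/2}\xi$ and $\bar X=G'^{1/2}\xi$. Extend $\bar X$ by Gaussian conditioning to a field on $\bb T^3$ with law $\bar\mu_t$. Since $\|G^{1/2}-G'^{1/2}\|\le\|G-G'\|^{1/2}$,
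\[
\E\|X-\bar X\|_2^2\le\|G-G'\|^{1/2}\big(\tr G^{1/2}+\tr G'^{1/2}\big).
\]
The first trace is at most $\tr\tilde P_{t/2}\le Ct^{-5/2}$. If $\bar G_t=\sum_k\sigma_k^2\,e_k\otimes e_k$ in the real Fourier basis, the second is the trace norm of the map $(z_k)\mapsto\sum_k\sigma_kz_ke_k$ from $\ell^2$ to $L^2(\tilde m)$. It is thus at most $C\sum_k\sigma_k\le Ct^{-3/2}$. By iii), $\E\|X-\bar X\|_2^2$ is small.

Let $d(x)^2=\E(X(x)-\bar X(x))^2$. Both fields have variances at most $Ct^{-C}$, so
\[
|\tilde G_t(x,y)-\bar G_t(x,y)|\le Ct^{-C}\big(d(x)+d(y)\big).
\]
Therefore, with a small error in $L^1$, we may replace $X,\tilde G_t,g$ by $\bar X,\bar G_t,\lambda$ in the definition of $V_t(X)$. Next apply ii) to $\bar G_t(x,\cdot)^3$, $\wick{\bar X^2}$ and $\wick{\bar X^4}$, whose $H^3$ norms have expectation at most $Ct^{-C}$. We find that $Z=V_t(X)-\bar V_t(\bar X)$ is small in $L^1$. The same argument shows that
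\[
Z'=\|f\|_{H^3}^{-1}\Big(\int\frac fu\,X\,d\tilde m-\int_{\bb T^3}f\bar X\,dx\Big)
\]
is small in $L^1$.

The variables $Z,Z'$ are Gaussian polynomials of degree at most $4$. So there is $c'>0$ such that, for all small $\gamma$, the event $|Z|+|Z'|>n^{-c'}$ has probability at most $C\exp(-n^{c'/2}/C)$. Also $V_t,\bar V_t\ge-Ct^{-C}$ pointwise. If $\gamma$ is small enough, this event therefore contributes less than any power of $n$ to $\E e^{-V_t}$ and $\E e^{-\bar V_t}$, both of which are at least $1$ by Jensen's inequality. Off this event the two weights have ratio $1+O(n^{-c'})$. It follows that
\[
\big|\nu_t(e^{i\la f/u,\psi\ra})-\bar\nu_t(e^{i\phi(f)})\big|\le Cn^{-c'}(1+\|f\|_{H^3}).
\]

Now $\Phi_n(f)=\la f/u,\psi\ra$. Apply Theorem \ref{t2} with $M=n^\epsilon$ and $\epsilon$ a small multiple of $\gamma$. For some $c>0$ and all $t\in[n^{-\gamma},2n^{-\gamma}]$ we get
\begin{equation}
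\label{final}
\big|\pi_n(e^{i\Phi_n(f)})-\bar\nu_t(e^{i\phi(f)})\big|\le Cn^{-c}(1+\|f\|_{H^3})^2 .
\end{equation}
Using \eqref{final} at two values of $t$ and summing along a geometric sequence shows that $\bar\nu_t(e^{i\phi(f)})$ converges as $t\to0$, with error $O(t^{c/\gamma})(1+\|f\|_{H^3})^2$. The limit is positive definite and continuous in $f$. By Minlos' theorem it is the characteristic functional of a measure $\bar\nu$, and \eqref{final} gives the stated bound after decreasing $c$. L\'evy's continuity theorem for $\mc D'(\bb T^3)$ gives convergence in law. \qed

\section{The replacement of the mass}
\label{s4}

In this section we prove Proposition \ref{p1}. We build the corrector on $\bb Z^3$ from the walk run up to a large time $T$, and afterwards move it to the torus.

\subsection{The heat kernel and local fields}

Let $\bar q_s(x)=(4\pi s)^{-3/2}e^{-|x|^2/4s}$.

\begin{proposition}[Dario--Gu {\cite[Theorem 1]{DG}}]
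\label{pDG}
For every $\delta>0$ there are $C,\sigma>0$ and random times $\mc T(y)$, with $\bb P(\mc T(y)\ge s)\le Ce^{-s^\sigma/C}$, such that for $x,y\in\mc C$ and $s\ge\max\{\mc T(y),C|x-y|\}$,
\[
|q_s(x,y)-\bar q_s(x-y)|\le Cs^{-2+\delta}e^{-|x-y|^2/Cs}.
\]
\end{proposition}

In every environment we also have the bound of Davies \cite{Dav},
\begin{equation}
\label{dav}
q_s(x,y)\le C\exp\{-c|x-y|^2/(s+|x-y|)\}.
\end{equation}

Following \cite{EKY}, we write $Z\prec B$, or $Z=O_\prec(B)$, if for all $\delta,N>0$ we have $\bb P(|Z|>T^\delta B)\le T^{-N}$ for large $T$, uniformly in the remaining parameters. A quantity attached to sites is set to zero unless these sites lie in the cluster. All variables below, and their Lipschitz constants in time, are bounded by powers of $T$. By \eqref{dav}, sites at distance more than $T$ make negligible contributions. Hence bounds $B\ge T^{-C}$ pass through the sums, suprema, time integrals and expectations that we take.

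For $1\le s\le2T$ we have
\begin{equation}
\label{lclt}
q_s(x,y)-\bar q_s(x-y)\prec(s+|x-y|^2)^{-2}.
\end{equation}
This follows from \eqref{dav} if $C|x-y|>s$, from Proposition \ref{pDG} if $s\ge\max\{T^\delta,C|x-y|\}$, and from $q_s\le1$ otherwise. Summing over a site gives
\begin{equation}
\label{l1}
\sum_{z\in\mc C}|q_s(x,z)-\bar q_s(x-z)|\prec s^{-1/2},\qquad
\sum_{z\in\mc C}|q_s(x,z)-q_s(y,z)|\prec|x-y|\,s^{-1/2}.
\end{equation}

A {\em field} is a translation covariant function $f(x)$ of the environment that vanishes off $\mc C$ and is bounded by a power of $T$. For $s\ge1$ it is {\em $s$-local} if, for all $\delta,N>0$, the variable $f(0)$ differs by $O_\prec(T^{-N})$ from a function of the environment within distance $s^{1/2}T^\delta$ of the origin. The indicator of $\mc C$ is $1$-local, because the radius of a finite cluster has an exponential tail \cite[Section 8.4]{Gr}. By \eqref{dav}, the walk leaves that ball before time $s$ with negligible probability. Thus $q_s(x,x)$ is $s$-local, and $Q_tf$ is $t$-local if $f$ is $s$-local and $t\ge s$.

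Let $f\prec B$ be $s$-local, and let $\varphi$ be deterministic and supported on at most $T^C$ sites. Then
\begin{equation}
\label{conc}
\sum_y\varphi(y)\big(f(y)-\bb Ef(0)\big)\prec B\,s^{3/4}\,\|\varphi\|_{\ell^2}.
\end{equation}
Indeed, replace $f$ by its local approximation, truncated at $T^\delta B$. The summands are then independent along each coset of $R\bb Z^3$, where $R=\lceil3s^{1/2}T^\delta\rceil$. Apply Hoeffding's inequality on each coset, and the Cauchy--Schwarz inequality to the sum over the $R^3$ cosets.

\subsection{A relaxation lemma}

Correctors are commonly controlled through the decay of the semigroup on centered fields, see \cite{GNO}. We need a decay exponent strictly larger than $1/2$.

\begin{lemma}
\label{relax}
Let $f\prec B$ be an $s$-local field with $\bb Ef(0)=0$. Then $Q_tf\prec B(s/t)^{5/8}$ for $s\le t\le2T$.
\end{lemma}

\begin{proof}
Replace $q_t$ by $\bar q_t$ using \eqref{l1}, and apply \eqref{conc}. As $\|\bar q_t\|_{\ell^2}\le Ct^{-3/4}$,
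\begin{equation}
\label{step}
Q_tf\prec B\big\{(s/t)^{3/4}+t^{-1/2}\big\}.
\end{equation}
We may assume $t\ge4s$. Put $t'=\sqrt{st}\le t/2$. By \eqref{step}, $Q_{t'}f\prec B(s/t)^{1/4}$. This field is $t'$-local. It is also centered, by the symmetry of $q_{t'}$ and translation invariance. Applying \eqref{step} to it at time $t-t'$ gains a further factor $(s/t)^{3/8}$.
\end{proof}

\subsection{The corrector}

Let $U_T=\int_0^Tq_s\,ds$ and $a_T=\bb E_0U_T(0,0)$. On $\mc C$ define
\[
v_T(x)=3\lambda\big(U_T(x,x)-a_T\big)+\zeta_x,\qquad \chi_T=\int_0^TQ_sv_T\,ds .
\]
Then $-\mc L\chi_T=v_T-Q_Tv_T$. Cut the time integral in $U_T$ at the powers of $2$. By \eqref{lclt} this writes $v_T$ as a sum of centered $2^j$-local fields of size $O_\prec(2^{-j})$. Lemma \ref{relax} gives, for $s\le2T$,
\begin{equation}
\label{chi}
Q_sv_T\prec(1+s)^{-5/8},\qquad\chi_T\prec T^{3/8},\qquad\chi_T(x)-\chi_T(y)\prec|x-y| .
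\end{equation}
For the last bound, write $Q_s=Q_{s/2}Q_{s/2}$ and use \eqref{l1} to obtain
\begin{equation}
\label{incr}
Q_sv_T(x)-Q_sv_T(y)\prec|x-y|(1+s)^{-9/8}.
\end{equation}
Integrating \eqref{lclt} in time, and using \eqref{dav} for $s\le1$, we also get $U_T\prec1$ and, for $x\ne y$,
\begin{equation}
\label{green}
U_T(x,y)-\int_0^T\bar q_s(x-y)\,ds\prec|x-y|^{-2},\qquad
\mc E_e\big(U_T(x,\cdot)\big)\prec(1+|x-e|)^{-4}.
\end{equation}
Here $|x-e|$ is the distance from $x$ to the bond $e$.

Three fields will survive the correction. With $R=T^{1/4}$, they are
\begin{align*}
\Gamma_T(x)&=\frac1{2D}\sum_y\omega_{xy}\big(\chi_T(y)-\chi_T(x)\big)^2,\\
H_T(x)&=\sum_{e=\{y,z\}}\big(\chi_T(y)+\chi_T(z)-2\chi_T(x)\big)\,\mc E_e\big(U_T(x,\cdot)\big),\\
\Sigma_T(x)&=\frac1\theta\sum_{|y-x|\le R}U_T(x,y)^3-\frac{\log R}{16\pi^2}.
\end{align*}

\begin{lemma}
\label{lW}
The field $W_T=\Gamma_T-3\lambda H_T+6\lambda^2\Sigma_T$ is $T$-local, and $W_T\prec1$. There is a number $\bar W$ such that $\bb E_0W_T(0)-\bar W\prec T^{-1/16}$.
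\end{lemma}

\begin{proof}
Locality follows from \eqref{dav}, and the bound from \eqref{chi} and \eqref{green}. For the last claim it suffices to show $W_{T'}-W_T\prec T^{-1/16}$ for $T'\in[T,2T]$, and to sum over dyadic scales. We have $v_{T'}-v_T\prec T^{-1}$ and
\[
\chi_{T'}-\chi_T=\int_T^{T'}Q_sv_{T'}\,ds+\int_0^TQ_s(v_{T'}-v_T)\,ds .
\]
By \eqref{incr} and \eqref{l1}, the increment of this function between $x$ and $y$ is $O_\prec(|x-y|T^{-1/8})$. So changing $\chi_T$ into $\chi_{T'}$ changes $\Gamma_T$ and $H_T$ by $O_\prec(T^{-1/8})$.

The function $F=U_{T'}(x,\cdot)-U_T(x,\cdot)$ is nonnegative and satisfies $-\mc LF\le q_T(x,\cdot)$. Hence $\sum_e\mc E_e(F)\le Tq_T(x,x)\prec T^{-1/2}$. The weights in $H_T$ are $O_\prec(T^{3/8})$, and the sum of the absolute values of its terms is $O_\prec(1)$. By the Cauchy--Schwarz inequality, changing $U_T$ into $U_{T'}$ changes $H_T$ by $O_\prec(T^{-1/16})$.

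Finally, $F\prec T^{-1/2}$, so the sum over $|y-x|\le R$ in $\Sigma_T$ changes by $O_\prec(R^{-1})$. For $R<|y-x|\le R'=T'^{1/4}$, \eqref{green} gives $U_{T'}(x,y)=(4\pi|x-y|)^{-1}+O_\prec(R^{-2})$. By \eqref{conc} for the indicator of $\mc C$, this annulus contributes $(16\pi^2)^{-1}\log(R'/R)+O_\prec(R^{-1})$.
\end{proof}

\subsection{The Green function on the torus}

From now on
\[
T=n^{9/5},\qquad\tau=T/n^2=n^{-1/5}.
\]
Define $q_s,U_T,v_T,\chi_T,W_T$ on $\mc C_n$ by the same formulas, with the same constant $a_T$.

We recall a fact about supercritical percolation (\cite{PP}, \cite[Section 7.4]{Gr}). With probability at least $1-Ce^{-cl}$, a box of side $l$ has a cluster touching all its faces, and no other cluster of diameter $l/10$ or more. Apply this to all boxes of side $\lceil n^\delta\rceil$ in the torus. Overlapping boxes have their large clusters connected. So, outside an event of probability $O(n^{-N})$, the cluster $\mc C_n$ is the only one of diameter at least $n^\delta$.

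The environment in a ball of radius $n/3$ of the torus can be extended to an i.i.d.\ environment on $\bb Z^3$. Since $T^{1/2}=n^{9/10}$, the two versions of our fields agree up to $O_\prec(n^{-N})$ in the concentric ball of radius $n/4$. Thus all the estimates above hold on the torus. For \eqref{conc} one first cuts $\varphi$ into boundedly many pieces.

Let $A,P_s,p_s,G_t$ refer to $(\mc C_n,m_n,L_n)$, so that $p_s=e^{-s}n^3q_{n^2s}$.

\begin{lemma}
\label{ltorus}
We have $\sup_{s>0}s^{3/2}p_s(x,y)\prec1$ and $\sup_{t\ge\tau}|G_t-\bar G_t|(x,y)\prec n^{-2/5}$. There are universal constants $c_0,c_1$ such that
\begin{align}
\label{tad}
G_0(x,x)&=an+c_0+n\big(U_T(x,x)-a_T\big)+O_\prec(n^{-1/10}),\\
\label{sun}
\int G_0(x,y)^3m_n(dy)&=\frac{\log n}{16\pi^2}+c_1+\Sigma_T(x)+O_\prec(n^{-1/10}).
\end{align}
Moreover, $\rho=G_0(x,\cdot)-nU_T(x,\cdot)$ satisfies $\la\rho,A\rho\ra\prec\tau^{-1/2}$.
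\end{lemma}

\begin{proof}
For $s\le\tau$ the bound on $p_s$ follows from \eqref{lclt}. For $\sigma\in[\tau,2\tau]$, \eqref{lclt} gives $p_\sigma-\bar p_\sigma\prec n^{-1}\tau^{-2}$. We claim that also, for $1\le j\le n^2$,
\[
\int p_\sigma(x,z)\bar p_{j\sigma}(z,y)\,m_n(dz)-\bar p_{(j+1)\sigma}(x,y)\prec n^{-1}\tau^{-2}e^{-j\sigma}.
\]
Replacing $p_\sigma$ by $\bar p_\sigma$ has this cost. Replacing the indicator of $\mc C_n$ by $\theta$ costs $n^{-3/2}\tau^{-9/4}e^{-j\sigma}$, by \eqref{conc}. The remaining Riemann sum has error at most $Cn^{-1}\tau^{-2}e^{-j\sigma}$. This proves the claim.

Write $s\in[\tau,n]$ as $k\sigma$ and telescope, using $\|P_\sigma\|_{\infty\to\infty}=e^{-\sigma}$. We get
\[
p_s-\bar p_s\prec n^{-1}\tau^{-3}se^{-s}=n^{-2/5}se^{-s}.
\]
For $s>n$ both kernels are at most $Cn^3e^{-s}$. The first two assertions follow.

Next, $\rho=G_\tau(x,\cdot)-\int_0^\tau(e^s-1)p_s(x,\cdot)\,ds$. In the norm $\la f,Af\ra^{1/2}$, the function $G_\tau(x,\cdot)$ has norm $G_{2\tau}(x,x)^{1/2}\prec\tau^{-1/4}$, and $p_s(x,\cdot)$ has norm at most $(p_s(x,x)/s)^{1/2}\prec s^{-5/4}$. This gives the last assertion. The same formula gives
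\begin{equation}
\label{split}
G_0(x,y)=nU_T(x,y)+\bar G_\tau(x,y)+O_\prec(\tau^{1/2}).
\end{equation}
Put $c_0=\int_0^\infty(\bar p_s(0,0)-\bar q_s(0))\,ds$. Then $\bar G_\tau(0,0)=\int_\tau^\infty\bar q_s(0)\,ds+c_0+O(\tau^{1/2})$. Taking expectations in Proposition \ref{pDG} gives $n(a-a_T)=\int_\tau^\infty\bar q_s(0)\,ds+O_\prec(n/T)$. This proves \eqref{tad}.

By \eqref{split} and \eqref{green},
\[
G_0(x,y)=\begin{cases}
nU_T(x,y)+O_\prec(nT^{-1/2}),&|x-y|\le R,\\
\bar G_0(x,y)+O_\prec(n|x-y|^{-2}+\tau^{1/2}),&|x-y|>R.
\end{cases}
\]
In $L^3(m_n)$ the main terms are $O_\prec(1)$ and the errors are $O_\prec(R^{-1}+\tau^{1/2})$. By \eqref{conc}, the integral of $\bar G_0^3$ over the second region is, up to $O_\prec(R^{-1})$,
\[
\int_{|z|>R/n}\bar G_0(0,z)^3dz=\frac{\log(n/R)}{16\pi^2}+c_1+O(R/n).
\]
This expansion, which defines $c_1$, holds because $\bar G_0(0,z)=(4\pi|z|)^{-1}+O(1)$. We obtain \eqref{sun}.
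\end{proof}

\subsection{Proof of Proposition \ref{p1}}

We choose
\begin{equation}
\label{kappa}
u=\exp(-\chi_T/n),\qquad\kappa=1-3\lambda c_0+6\lambda^2c_1+\bar W .
\end{equation}
By \eqref{chi}, $u-1\prec\eta$, where $\eta=T^{3/8}/n=n^{-13/40}$. Taylor's formula and the bound $nQ_Tv_T\prec n^{-1/8}$ give
\begin{equation}
\label{Lu}
\frac{L_nu}u=-n\mc L\chi_T+\Gamma_T+O_\prec(n^{-1})=nv_T+\Gamma_T+O_\prec(n^{-1/8}).
\end{equation}

We now compute the effect of $u$ on the counterterms. The bound $u-1\prec\eta$ alone is not enough, because $G_0(x,x)$ is of order $n$. Fix $x\in\mc C_n$. Put $\alpha(y)=u(y)^2/u(x)^2$, and $\alpha_e=u(y)u(z)/u(x)^2$ for $e=\{y,z\}$. Consider the symmetric bilinear forms given by
\begin{align*}
\mc A(f,f)&=\frac1n\sum_e\mc E_e(f)+\int f^2dm_n,\\
\mc A'(f,f)&=\frac1n\sum_e\alpha_e\mc E_e(f)+\int\alpha f^2dm_n,
\end{align*}
and $\mc B=\mc A'-\mc A$. The functions $F=G_0(x,\cdot)$ and $F'=u(x)^2\tilde G_0(x,\cdot)$ satisfy $\mc A(F,f)=f(x)=\mc A'(F',f)$ for all $f$. Hence $h=F'-F$ satisfies $\mc A'(h,f)=-\mc B(F,f)$. Taking $f=F'$ and $f=h$, we get
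\begin{equation}
\label{pert}
h(x)=-\mc B(F,F)+\mc A'(h,h),
\end{equation}
and, by the Cauchy--Schwarz inequality,
\[
\mc A'(h,h)\prec\frac1n\sum_e(\alpha_e-1)^2\mc E_e(F)+\int(\alpha-1)^2F^2dm_n .
\]

By \eqref{chi}, $\alpha_e-1\prec\min\{\eta,(1+|x-e|)/n\}$. Write $F=nU_T(x,\cdot)+\rho$. From \eqref{green} and Lemma \ref{ltorus},
\[
\frac1n\sum_e|\alpha_e-1|\,\mc E_e\big(nU_T(x,\cdot)\big)\prec1,\qquad
\frac1n\sum_e|\alpha_e-1|\,\mc E_e(\rho)\prec\eta\tau^{-1/2}=n^{-9/40},
\]
and $\|F\|_2\prec1$. Therefore $\mc A'(h,h)\prec\eta$. In $\mc B(F,F)$ we can drop $\rho$ at cost $O_\prec(n^{-9/80})$. We can drop the integral and replace $\alpha_e-1$ by $\log\alpha_e$ at cost $O_\prec(\eta)$. What remains is $-H_T(x)$. So \eqref{pert} becomes
\begin{equation}
\label{feed}
u(x)^2\tilde G_0(x,x)=G_0(x,x)+H_T(x)+O_\prec(n^{-1/10}).
\end{equation}

By \eqref{sun} the rows of $G_0$ are $O_\prec(1)$ in $L^3$. Young's inequality for kernels then bounds $G_0:L^{6/5}\to L^6$, and duality gives $\|h\|_6^2\prec\mc A(h,h)\prec\eta$. Consequently
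\begin{equation}
\label{b0}
\tilde b_0(x)=6\lambda^2\big(1+O_\prec(\eta)\big)\|F'\|_3^3=6\lambda^2\|F\|_3^3+O_\prec(\eta^{1/2}).
\end{equation}
Insert \eqref{rn}, \eqref{tad}, \eqref{sun}, \eqref{Lu}, \eqref{feed} and \eqref{b0} into \eqref{w}. The terms of order $n$ and $\log n$ cancel. By \eqref{kappa} and Lemma \ref{lW},
\begin{equation}
\label{wfinal}
w=r-\big(W_T-\bb E_0W_T(0)\big)+O_\prec(n^{-1/10}).
\end{equation}

We can now check the three assertions. In each case the almost sure statement follows from the Borel--Cantelli lemma.

For ii), apply \eqref{conc} to the Fourier modes $e_k(z)=e^{2\pi ik\cdot z}$, of which only $n^3$ are distinct on the lattice. This gives
\[
\int e_k\,dm_n=\mathbf 1_{\{k\in n\bb Z^3\}}+O_\prec(n^{-3/2}),\qquad
\int e_k\big(W_T-\bb E_0W_T(0)\big)dm_n\prec n^{-3/20}.
\]
Now use \eqref{wfinal}, $u-1\prec\eta$ and $\sum_k(1+|k|)|\hat F(k)|\le C\|F\|_{H^3}$. In particular $\tilde m(\mc C_n)\le2$.

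For i), the bound on $g$ is clear, and $w\prec1$ by \eqref{wfinal}. The estimate $p_s\le Ms^{-3/2}$ for all $s$ is equivalent, up to universal factors, to the Nash inequality
\[
\|f\|_2^{10/3}\le CM^{2/3}\la f,Af\ra\|f\|_1^{4/3},
\]
see \cite[Theorem 2.1]{CKS}. Each factor changes by a bounded ratio under the correction. So Lemma \ref{ltorus} gives $\sup_ss^{3/2}\tilde p_s\prec1$.

For iii), the quadratic forms $\int f\tilde Af\,d\tilde m$ and $\int fAf\,dm_n$ have ratio $1+O_\prec(\eta)$. The same then holds for their inverse matrices, which are the kernels $\tilde G_0$ and $G_0$. The operator $A'=u\tilde Au^{-1}$ is self-adjoint in $L^2(m_n)$, and its inverse has kernel $u(x)\tilde G_0(x,y)u(y)$. Since $\|G_0\|\le1$, we get $\|A'^{-1}-A^{-1}\|\prec\eta$. The identity
\[
(A-z)^{-1}-(A'-z)^{-1}=A(A-z)^{-1}\,(A^{-1}-A'^{-1})\,A'(A'-z)^{-1}
\]
bounds the left side by $O_\prec(\eta)$ on the rays $\arg z=\pm\pi/4$. Cauchy's formula gives $\|e^{-tA'}-e^{-tA}\|\prec\eta/t$. Hence the kernel $u(x)\tilde G_t(x,y)u(y)-G_t(x,y)$ has operator norm $O_\prec(\eta/t)$. Remove the factors $u$ at cost $O_\prec(\eta)$, and compare $G_t$ with $\bar G_t$ by Lemma \ref{ltorus}. \qed

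\section{The cutoff theorem}
\label{s5}

Fix an $M$-regular network and $t\in(0,1]$. Write $\ell=t^{1/2}$, $G=G_t$, $P=P_t$, $p=p_t$, $V=V_t$ and $\beta=w+b_t$. The notation $x\lesssim y$ means $x\le C(M\log(e/t))^Cy$ with $C$ universal. The derivative of $\nu_t$ with respect to $\log t$ will gain a power of $t$, so we can afford logarithmic losses everywhere.

\subsection{A coupling lemma}

Gradients are taken in $L^2(m)$, so that $\nabla V=g\wick{\phi^3}+\beta\phi$. Put
\[
\dot b(x)=\partial_tb_t(x)=-18\,g(x)\int p(x,y)G(x,y)^2g(y)\,m(dy),
\]
\[
\mc R(\phi)=\frac12\la\nabla V,P\nabla V\ra+\frac12\int\dot b\,\wick{\phi^2}\,dm .
\]
Since $\partial_tG_t=-P$, differentiating $\int H\,d\mu_t$ in $t$ amounts to applying $\partial_t-\frac12\tr(P\nabla^2)$ to $H$. This operator annihilates Wick powers. For $F=e^{i\la f,\phi\ra}$ it follows that
\begin{equation}
\label{flow}
\frac d{dt}\nu_t(F)=\nu_t\Big(F\Big\{\frac12\la f,Pf\ra+i\la Pf,\nabla V\ra\Big\}\Big)-\Cov_{\nu_t}(F,\mc R).
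\end{equation}

Let $|h|^2=\la h,G^{-1}h\ra\ge\la h,Ah\ra$ be the Cameron--Martin norm. Let $(X_\sigma)_{\sigma\in[0,1]}$ be a Brownian motion in $\bb R^\Lambda$ with covariance $\sigma G$. Its Wick powers $X^{[k]}_\sigma$, taken with variance $\sigma G(x,x)$, are martingales. We omit the index when $\sigma=1$. As in \cite{BG}, we single out the drift
\[
y_\sigma=-G\big(gX_\sigma^{[3]}\big),\qquad Y=\int_0^1y_\sigma\,d\sigma .
\]
The letter $\mc N$ denotes a nonnegative function of the Brownian path, which may change from line to line, with $\E\mc N^q\lesssim1$ for each fixed $q$.

\begin{lemma}[Coupling lemma]
\label{lc}
\leavevmode
\begin{itemize}
\item[i)] If $\nu_t(B)=e^{-I}>0$, one can couple the Brownian motion with a random function $K$ so that $X+Y+K$ has law $\nu_t(\,\cdot\,|B)$ and $\E|K|^2\lesssim1+I$.
\item[ii)] There is a deterministic number $z$ such that, for all $K\in\bb R^\Lambda$ and $\phi=X+Y+K$,
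\[
\Psi(\phi):=t^{3/4}\big(|\mc R(\phi)-z|+\|\nabla V(\phi)\|_2\big)\le\mc N(1+|K|)^6 .
\]
\end{itemize}
\end{lemma}

Let us deduce Theorem \ref{t2}, using Marton's device of conditioning on a bad event \cite{Ma}. Apply i) to $B=\{\Psi>s\}$. By Markov's inequality, with positive probability both $\mc N\lesssim1$ and $|K|^2\lesssim1+I$. Then ii) gives $s\lesssim(1-\log\nu_t(\Psi>s))^3$. Integrating this tail bound gives $\nu_t(\Psi)\lesssim1$. By \eqref{flow},
\[
\Big|\frac d{dt}\nu_t(F)\Big|\lesssim(1+\|f\|_2)^2\,t^{-3/4}.
\]
Since $\Lambda$ is finite, $\nu_t(F)$ is continuous at $t=0$. Integration in $t$ proves the theorem.

\subsection{Gaussian estimates}

Let $G^{(k)}$ be the operator with kernel $G(x,y)^k$. We have $G_s(x,y)\le2Ms^{-1/2}$ and $G(x,y)^k=k\int_t^\infty G_s(x,y)^{k-1}p_s(x,y)\,ds$. Therefore, for $1\le k\le6$,
\begin{equation}
\label{ker}
G(x,y)^k\lesssim\int_t^\infty s^{-\frac{k-1}2}p_s(x,y)\,ds,\qquad
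\int G(x,y)^km(dy)\lesssim\ell^{-(k-3)_+}.
\end{equation}
Also $G(x,y)\lesssim\ell^{-1}$, so that $|\beta|+t|\dot b|\lesssim1$.

Let $\mc S$ be the set of numbers $2^jt$, $j\ge0$, that are at most $1$, and let $s_*$ be the largest. Put
\[
\delta_s(h)^2=\la h,(1-P_s)h\ra=(1-e^{-s})\|h\|_2^2+\frac12\iint p_s(x,y)\big(h(x)-h(y)\big)^2 .
\]
For $\alpha\in\{1/2,1\}$ define the norms
\[
[h]_\alpha=\max_{s\in\mc S}s^{-\alpha/2}\delta_s(h),\qquad
\|F\|_{-\alpha}=\ell^\alpha\|F\|_\infty+\sum_{s\in\mc S}s^{\alpha/2}\|P_sF\|_\infty .
\]
Note that $\|h\|_2\le C[h]_\alpha$. The Cauchy--Schwarz inequality gives $\|(1-P_s)h^k\|_1\le C\delta_s(h)\|h^{k-1}\|_2$. Writing $1=(1-P_t)+\sum_{s\in\mc S,\,s<s_*}P_s(1-P_s)+P_{s_*}$, we obtain
\begin{equation}
\label{dual}
\Big|\int Fh^k\,dm\Big|\le C\|F\|_{-\alpha}\,[h]_\alpha\,\|h^{k-1}\|_2,\qquad k=1,2,3 .
\end{equation}
For every $K\in\bb R^\Lambda$,
\begin{equation}
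\label{K}
[K]_1\le|K|,\qquad[K]_{1/2}^2\le|K|\,\|K\|_2,\qquad\|K\|_6\lesssim|K| .
\end{equation}
The first two bounds follow from $1-P_s\le\min\{1,sA\}$. The third follows by duality from $\|G\|_{6/5\to6}\lesssim1$, which is Young's inequality combined with \eqref{ker} for $k=3$.

We also need a way to pass from variances to suprema. Suppose that each $F(x)$ is a Gaussian polynomial of degree at most $4$, with $\E F(x)^2\le\varsigma^2$. Then
\begin{equation}
\label{sup}
\|P_sF\|_\infty\le\mc N\varsigma\qquad\text{for each }s\ge t/4 .
\end{equation}
Indeed, $\|P_sF\|_\infty^q\le Ms^{-3/2}\int|F|^qdm$ and $\E|F(x)|^q\le(q^2\varsigma)^q$. Take $q$ of order $\log(M/t)$.

\begin{lemma}
\label{lg}
For $k\le3$, each $\sigma\in[0,1]$ and each deterministic function $\gamma$ with $\|\gamma\|_\infty\lesssim1$,
\[
\ell^{k/2}\|X_\sigma^{[k]}\|_\infty+\|\gamma X\|_{-1/2}+\|\gamma X_\sigma^{[2]}\|_{-1}\le\mc N,
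\]
with moment bounds uniform in $\sigma$. Moreover,
\[
\|Y\|_6+[Y]_{1/2}+\big|G(gX^{[2]}Y)\big|\le\mc N .
\]
\end{lemma}

\begin{proof}
The field $X_\sigma$ is the image under $P_{t/4}$ of a field with covariance $\sigma G_{t/2}$. So \eqref{sup} bounds the first term. By \eqref{ker} and the positivity of the kernels, $P_{s/2}(\gamma X)$ and $P_{s/2}(\gamma X_\sigma^{[2]})$ have pointwise variances $\lesssim s^{-1/2}$ and $\lesssim s^{-1}$. Another use of \eqref{sup} bounds the next two terms.

The covariance operator of $Y$ is a constant multiple of $GgG^{(3)}gG$. By \eqref{ker} and Schur's test, $\|G^{(3)}\|\lesssim1$, so this operator is $\lesssim G^2\le A^{-2}$. Hence $\E Y(x)^2\lesssim\int G(x,y)^2m(dy)\lesssim1$ and
\[
\E\,\delta_s(Y)^2\lesssim\tr\big(A^{-2}(1-P_s)\big)=\int_0^s\tr G_{s'}\,ds'\lesssim s^{1/2}.
\]

By Wick's formula, $\E|G(gX^{[2]}Y)|^2$ is bounded, up to a factor $\lesssim1$, by a finite sum of integrals of products of kernels $G(x_i,x_j)$. They are indexed by connected $4$-regular multigraphs on four vertices without loops. In such a graph, complementary pairs of vertices carry the same number of edges. So the three multiplicities are $(3,1,0)$, $(2,2,0)$ or $(2,1,1)$.

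The first integral is $\tr(G^{(3)}G)^2\le\|G^{(3)}\|^2\tr G^2\lesssim1$. The second is $\tr(G^{(2)})^4$. By \eqref{ker}, the kernel of $(G^{(2)})^2$ is
\[
\lesssim\int_t^\infty\!\!\int_t^\infty(ss')^{-1/2}p_{s+s'}(x,y)\,ds\,ds'\le\pi G(x,y),
\]
so this trace is $\lesssim\tr G^2\lesssim1$. The third case reduces to the second by $2xy\le x^2+y^2$. Hypercontractivity gives the higher moments.
\end{proof}

\subsection{Proof of the coupling lemma, part $i)$}

We use the following representation of the relative entropy $H$.

\begin{proposition}[F\"ollmer; see {\cite[Section 2]{Le}}]
For every adapted process $v$, the law $\pi$ of $X+\int_0^1v_\sigma d\sigma$ satisfies $H(\pi|\mu_t)\le\frac12\E\int_0^1|v_\sigma|^2d\sigma$. Every $\pi$ of finite entropy has such a representation with equality, on a suitable filtered space.
\end{proposition}

Put $J(v)=\E[V(X+\int_0^1v_\sigma d\sigma)+\frac12\int_0^1|v_\sigma|^2d\sigma]$ and $\mc Z=\mu_t(e^{-V})$. For any $\pi$,
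\[
H(\pi|\nu_t)=H(\pi|\mu_t)+\pi(V)+\log\mc Z .
\]
Taking for $\pi$ the law of $X+Y$ gives $J(y)+\log\mc Z\ge0$. Now take $\pi=\nu_t(\,\cdot\,|B)$ and write its optimal drift as $y+k$. Then $J(y+k)+\log\mc Z=I$. Hence $J(y+k)-J(y)\le I$.

Let $K=\int_0^1k_\sigma d\sigma$ and $h=Y+K$. These have finite moments of all orders, because $\pi$ has a bounded density with respect to $\mu_t$. By the martingale property,
\[
\E\la gX^{[3]},K\ra=\E\int_0^1\la gX_\sigma^{[3]},k_\sigma\ra\,d\sigma .
\]
This cancels the cross term in $\frac12\E\int_0^1|y_\sigma+k_\sigma|^2d\sigma$. Expanding $V$, we are left with
\begin{equation}
\label{energy}
\E\Big[\frac12|K|^2+\frac14\int gh^4+3\int gX^{[2]}YK+\frac32\int gX^{[2]}K^2+\Theta(h)\Big]\le I+\E\Big[\frac14\int gY^4+\Theta(Y)\Big],
\end{equation}
where $\Theta(h)=\int(gXh^3+\beta Xh+\frac12\beta h^2)\,dm$.

By \eqref{dual} and Lemma \ref{lg}, the last expectation is $\lesssim1$. Put $\mc D=1+|K|^2+\|h\|_4^4$. Then $\|K\|_2\le\mc N\mc D^{1/4}$, and \eqref{K} gives $[h]_{1/2}\le\mc N\mc D^{3/8}$. The same two results now give
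\[
\Big|\int gX^{[2]}YK\Big|\le\mc N\mc D^{1/2},\qquad
\Big|\int gX^{[2]}K^2\Big|\le\mc N\mc D^{3/4},\qquad
|\Theta(h)|\le\mc N\mc D^{7/8}.
\]
Since $g\ge1/M$, \eqref{energy} and H\"older's inequality yield $\E\mc D\lesssim1+I+(\E\mc D)^{7/8}$. Therefore $\E\mc D\lesssim1+I$. \qed

\subsection{Proof of the coupling lemma, part $ii)$}

Let $h=Y+K$, so that $\|h\|_6+[h]_{1/2}\le\mc N(1+|K|)$. From
\[
\wick{\phi^3}=X^{[3]}+3X^{[2]}h+3Xh^2+h^3
\]
and Lemma \ref{lg} we get $\|\nabla V\|_2\le\mc N\ell^{-3/2}(1+\|h\|_6)^3$, as required.

Insert the same expansion into $t\la\nabla V,P\nabla V\ra$. Each term of total Wick degree at most $3$ in $X$ is bounded by $\mc Nt\ell^{-3/2}(1+\|h\|_6)^6$. Define
\[
S=t\la gX^{[3]},P(gX^{[3]})\ra+t\int\dot b\,X^{[2]}dm,\qquad S'=2t\la gX^{[3]},P(\beta X)\ra .
\]
Regard $S$ as a polynomial in $X$, and put $S_1=\nabla S$ and $S_2=\frac12\nabla^2S$. Then
\begin{equation}
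\label{R}
\big|2t\mc R(\phi)-S-S'-\la S_1,h\ra-S_2(h,h)\big|\le\mc N\ell^{1/2}(1+|K|)^6 .
\end{equation}
We estimate the terms in turn, writing the site as a subscript.

{\em The terms $S$, $S'$ and $\la S_1,K\ra$.} The product formula for Wick powers and the definition of $\dot b$ give
\[
S-\E S=t\iint g_xg_yp_{xy}\Big(\wick{X_x^3X_y^3}+9G_{xy}\wick{X_x^2X_y^2}-9G_{xy}^2\wick{(X_x-X_y)^2}\Big).
\]
If $|k_{xy}|\le1$ and $1\le i+j\le6$, the variance of $\iint k_{xy}p_{xy}\wick{X_x^iX_y^j}$ is $\lesssim\ell^{-(i+j-3)_+}$. To see this, bound each product of $i+j$ covariances by the sum of their $(i+j)$-th powers, and use \eqref{ker}. So the first two terms above have variance $\lesssim t^2\ell^{-3}=\ell$. The same rule, applied to $X_x^{[3]}X_y=\wick{X_x^3X_y}+3G_{xy}X_x^{[2]}$, gives $\E S'^2\lesssim\ell$.

The third term is $-\wick{\la X,\mc QX\ra}$ for an operator with $0\le\mc Q\lesssim1-P\le tA$. Its variance is
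\[
2\tr(G^{1/2}\mc QG^{1/2})^2\lesssim t^2\tr P_{2t}\lesssim\ell .
\]
Thus $\Var S\lesssim\ell$. Since $S$ has degree $6$, its chaos expansion gives $\E\la S_1,GS_1\ra\le6\Var S$. Hence
\begin{equation}
\label{S01}
|S-\E S|+|S'|+|GS_1|\le\mc N\ell^{1/2},\qquad|\la S_1,K\ra|\le\mc N\ell^{1/2}|K| .
\end{equation}

{\em The term $S_2$.} Using $2h_xh_y=h_x^2+h_y^2-(h_x-h_y)^2$, we find
\[
S_2(h,h)=\int\Xi\,h^2dm-\frac{9t}2\iint g_xg_yp_{xy}X_x^{[2]}X_y^{[2]}(h_x-h_y)^2,
\]
\[
\Xi=t\big\{6gX\,P(gX^{[3]})+9gX^{[2]}P(gX^{[2]})+\dot b\big\}.
\]
The term with the double integral is at most $\mc N\delta_t(h)^2\le\mc N\ell[h]_{1/2}^2$ in absolute value. We have $\|\Xi\|_\infty\le\mc N$, and $\E\,\Xi=0$ by the definition of $\dot b$.

Each Wick pairing in $\E\,\Xi_x\Xi_{x'}$ has four lines, at least one of which joins the two factors. Bounding the other three by $\sup G\lesssim\ell^{-1}$, we see that this covariance is $\lesssim\ell\,[(1+P)G(1+P)](x,x')$. So $P_{s/2}\Xi$ has pointwise variance $\lesssim\ell s^{-1/2}$, and \eqref{sup} gives $\|\Xi\|_{-1/2}\le\mc N\ell^{1/2}$. By \eqref{dual} and polarization, for all $h,h'$,
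\begin{equation}
\label{S2}
|S_2(h,h')|\le\mc N\ell^{1/2}[h]_{1/2}[h']_{1/2}.
\end{equation}

{\em The term $\la S_1,Y\ra$.} Its mean need not be small, but only its variance matters. We bound the variance by the Poincar\'e inequality on Wiener space, in the spirit of \cite{LOTT}. For a function $Z$ of the path, let $D_\sigma Z(k)$ be its derivative under a shift by $k$ from time $\sigma$ on. Then $\Var Z\le\int_0^1\E\sup_{|k|\le1}|D_\sigma Z(k)|^2d\sigma$. For $Z=\la S_1,Y\ra$,
\[
D_\sigma Z(k)=2S_2(k,Y)-3\int_\sigma^1\!\!\int gX_{\sigma'}^{[2]}\,k\,(GS_1)\,dm\,d\sigma' .
\]
By \eqref{S2}, the first term is at most $\mc N\ell^{1/2}|k|$. By \eqref{dual} with $\alpha=1$, polarization and \eqref{K}, the inner integral is at most $C\|gX^{[2]}_{\sigma'}\|_{-1}|k|\,|GS_1|$. Lemma \ref{lg} and \eqref{S01} then give $\Var Z\lesssim\ell$, and so $|Z-\E Z|\le\mc N\ell^{1/2}$.

Put $z=\E[S+\la S_1,Y\ra]/(2t)$. Inserting these estimates into \eqref{R}, we obtain
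\[
|\mc R(\phi)-z|\le\mc N\,t^{-3/4}(1+|K|)^6,
\]
which completes the proof of Lemma \ref{lc}. \qed

\end{document}
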